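\documentclass[a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Conv}{Convention}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cMm}{\smash{\overline{\mathcal{M}}}}
\newcommand{\sO}{\mathscr{O}}

\begin{document}

\title{Complete subvarieties of double ramification loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete subvariety of a twisted double ramification locus
in genus $g$ has dimension at most $\log_2 g+2\log_2\log_2 g+O(1)$.
The bound is independent of the twist, the number of markings and the
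ramification data, so it holds for every projectivized stratum of
$k$-differentials. It comes from an inequality between kappa classes,
obtained by pulling back the theta divisor to the square of the universal
curve. The same inequality bounds the dimension of any complete subvariety
of $\cM_g$ in terms of a pseudo-effective threshold of its relative
canonical class.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Complete families in the double ramification locus}
Fix $g\geq 2$, an integer $k\neq 0$ and integers
$\underline{\tau}=(\tau_1,\ldots,\tau_n)$ with sum $k(2g-2)$. The double
ramification locus $\DR^k_{g,\underline{\tau}}\subset\cM_{g,n}$ consists of
the marked curves $(X,\underline{p})$ with
\begin{equation}\label{eq:DR}
  \sO_X\Big(\sum_{i=1}^n\tau_ip_i\Big)\simeq\omega_X^{\otimes k}.
\end{equation}
It is the zero locus of an Abel--Jacobi section, and also a projectivized
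stratum of $k$-differentials. Hain \cite{Ha} and Dudin \cite{Du} extend this
section over parts of the boundary in order to compute the class of its zero
locus. We ask how large a family satisfying \eqref{eq:DR} can be before it is
forced to degenerate.

For $\cM_g$ itself this is a classical problem. Complete subvarieties have
dimension at most $g-2$ by Diaz's theorem \cite{Di}, while iterated Kodaira
constructions only reach dimensions of order $\log g$, see \cite{HM}.
In $\cM_{g,n}$ the upper bound is $g-1$, see \cite{Lo}.

For strata the question was taken up by Chen \cite{Ch1}, and it is surveyed in
\cite{CY}. When $k>0$ and some $\tau_i\leq -k$, the stratum is affine
\cite{Ch3}; see \cite{CT} for an approach by flat geometry. The strata of
finite area are much less understood. For holomorphic abelian differentials,
Mullane \cite{Mu} recently excluded complete curves when $g\leq 5$ and for
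some signatures in genus $6$. For arbitrary $g$, $k$ and $\underline{\tau}$ we
know of no published bound that is sublinear in $g$.

\subsection{Content of the present paper}
Let $b(g)$ be the largest integer $d$ such that
\begin{equation}\label{eq:bound}
  \Big(\frac{2g}{g+1}\Big)^{d+1}\leq 1+(g-1)\binom{d+1}{2}.
\end{equation}
Taking logarithms gives first $b(g)=O(\log g)$ and then
\[
  b(g)\leq\log_2g+2\log_2\log_2g+O(1).
\]
For instance $b(100)=12$ and $b(10^6)=27$.

\begin{thm}\label{thm:A}
Let $k\neq0$, and let $Z\subset\cMm_{g,n}$ be a complete irreducible
subvariety all of whose points satisfy \eqref{eq:DR}. Then $\dim Z\leq b(g)$.
If $Z$ meets the boundary, then $\dim Z\leq 1$.
\end{thm}

Inside a double ramification locus, the upper bound thus has the order of
magnitude of the largest known complete subvarieties of $\cM_g$. The proof
only uses a numerical form of \eqref{eq:DR}, with real coefficients allowed.

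Our second result concerns all complete families of smooth curves. For such a
family $\pi:C\to B$ write $K=c_1(\omega_\pi)$ and $\kappa_a=\pi_*K^{a+1}$.

\begin{thm}\label{thm:B}
Let $\pi:C\to B$ be a family of smooth curves of genus $g$ over a smooth
projective variety, whose moduli map is generically finite onto its image.
If $t>0$ and
\[
  K-\frac{t}{2g-2}\,\pi^*\kappa_1
\]
is pseudo-effective, then $\dim B<8\lceil\log_2(2g-2)\rceil/t$.
\end{thm}

When $B$ is a curve, Riemann--Roch shows that the hypothesis always holds with
$t=1/2$. This is the function field case of one of Zhang's inequalities for
successive minima \cite{Zh}. By theorem \ref{thm:B}, it can hold for no fixed
$t>0$ along a sequence of complete families whose dimension grows faster
than $\log g$.

These results leave two main questions open. We do not decide whether
$\DR^k_{g,\underline{\tau}}$ ever contains a complete curve, and so we do not
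claim that theorem \ref{thm:A} is sharp. Nor do we improve Diaz's bound for
arbitrary families.

In section \ref{sec:theta} we prove the inequality between kappa classes on
which both theorems rest. Pulling back the theta divisor to the square of a
curve goes back to Mumford's work on the Mordell conjecture \cite{Mum}, and
the class we use is a special case of the pullbacks computed in \cite{Ha,Du}.
We take high powers of it. The diagonal then contributes a negative term,
which is exponentially large in the dimension of the base. In section
\ref{sec:DR} we combine this with Chen's relations among tautological classes
on strata \cite{Ch2}. They make the kappa classes a concave sequence, and
concavity removes the dependence on $k$, $n$ and $\underline{\tau}$.
In section \ref{sec:general} we iterate the inequality to obtain theorem
\ref{thm:B}.

\section{The theta divisor on the square of the universal curve}
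\label{sec:theta}

\begin{Conv}
We work over $\C$, with real coefficients and modulo numerical equivalence.
Unless stated otherwise, $\pi:C\to B$ is a family of smooth curves of genus
$g\geq2$ over a smooth connected projective variety of dimension $d\geq1$.
Every complete irreducible subvariety of $\cM_{g,n}$ of positive dimension is
the image of such a base under a generically finite moduli map. We write $C^r$
for the fiber powers over $B$ and omit pullbacks from $B$. We have
$\kappa_{-1}=0$ and $\kappa_0=2g-2$, and we set
\[
  \rho=\frac{2g}{g+1}.
\]
\end{Conv}

We use the following standard facts.
\begin{enumerate}
\item[(P1)] The class $K$ is nef, hence so is $\kappa_1$
  \cite[Ch.~XIV]{ACG}.
\item[(P2)] If $D_1,\ldots,D_n$ are the marked sections of the universal curve
  over $\cMm_{g,n}$, then $\pi_*\big((K+\sum_iD_i)^2\big)$ is ample \cite{Co}.
\item[(P3)] If a divisor $L$ on $C$ has degree $0$ on the fibers, then
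  $-\pi_*(L^2)$ is nef. After restriction to a curve in $B$, this is the Hodge
  index theorem. The class is twice the pullback of the theta divisor along
  the section of the jacobian defined by $L$, see \cite{Du}.
\item[(P4)] If $A,A',H_1,\ldots,H_r$ are nef divisors on a projective variety
  of dimension $N+r$, then the numbers $s_i=A^iA'^{\,N-i}H_1\cdots H_r$ satisfy
  $s_i^2\geq s_{i-1}s_{i+1}$. These are the Khovanskii--Teissier inequalities
  \cite[\S1.6]{La}. Perturbing by an ample class shows that $(s_i)$ is a limit
  of positive log-concave sequences.
\end{enumerate}

Call a class on $B$ \emph{admissible} if it is a product of kappa classes and
nef divisors. By (P1), an admissible class is the pushforward of a product of
nef divisors on some $C^r$.

Let $K_1,K_2$ be the two pullbacks of $K$ to $C^2$, and let $\Delta$ be the
diagonal.

\begin{lem}\label{lem:nef}
The class $T=(g+1)(K_1+K_2)-2(g-1)\Delta$ is nef on $C^2$.
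\end{lem}

\begin{proof}
The family $\phi:C^3\to C^2$ has two tautological sections $S_1,S_2$. They
satisfy
\[
  \phi_*(S_i^2)=-K_i,\qquad \phi_*(S_iK)=K_i,\qquad \phi_*(S_1S_2)=\Delta.
\]
The divisor $L=(g-1)(S_1+S_2)-K$ has degree $0$ on the fibers, and
\begin{align*}
  -\phi_*(L^2)&=(g-1)^2(K_1+K_2-2\Delta)+2(g-1)(K_1+K_2)-\kappa_1\\
  &=(g-1)T-\kappa_1.
\end{align*}
Now apply (P3) and (P1).
\end{proof}

\begin{prop}\label{prop:main}
Let $2\leq N\leq d+2$, and let $Y$ be an admissible class of codimension
$d+2-N$. Then
\begin{equation}\label{eq:main}
  (\rho^N-1)\,\kappa_{N-2}\,Y\;\leq\;
  2^{-N}\sum_{i=1}^{N-1}\binom{N}{i}\kappa_{i-1}\,\kappa_{N-i-1}\,Y.
\end{equation}
\end{prop}

\begin{proof}
Put $A=(g+1)(K_1+K_2)$, so that
\[
  T^N=A^N-2(g-1)\,\Delta\sum_{j=0}^{N-1}T^jA^{N-1-j}.
\]
Identify $\Delta$ with $C$. Its normal bundle has class $-K$, so $A$ restricts
to $(2g+2)K$ and $T$ restricts to $4gK$. We sum the geometric series and push
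forward along $q:C^2\to B$ to get
\[
  q_*(T^N)=(g+1)^N\sum_{i=1}^{N-1}\binom Ni\kappa_{i-1}\kappa_{N-i-1}
  -\big((4g)^N-(2g+2)^N\big)\kappa_{N-2}.
\]
The terms $i=0$ and $i=N$ are absent because $\kappa_{-1}=0$. By lemma
\ref{lem:nef}, $q_*(T^N)\,Y$ is an intersection number of nef divisors on some
$C^{r+2}$, so it is non-negative. Dividing by $(2g+2)^N$ gives
\eqref{eq:main}.
\end{proof}

\section{Complete families in the double ramification locus}
\label{sec:DR}

\subsection{Families of smooth curves}
Assume that $\pi$ has disjoint sections $D_1,\ldots,D_n$, and that the moduli
map $B\to\cM_{g,n}$ is generically finite onto its image. Assume also that
\begin{equation}\label{eq:num}
  K=\eta+\sum_{i=1}^na_iD_i
\end{equation}
for some real numbers $a_i$ and some divisor class $\eta$ on $B$. Set
$\alpha_i=a_i+1$, and let $\psi_i$ be the restriction of $K$ to $D_i\simeq B$.
The relations in the next lemma are those of \cite{Ch2}.

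\begin{lem}\label{lem:kappa}
The class $\eta$ is nef and $\eta^d>0$. Every $\alpha_i$ is positive, and for
$j\geq1$ we have
\[
  \kappa_{j-1}=u(j)\,\eta^{j-1},\qquad\text{where}\quad
  u(x)=\sum_{i=1}^n\alpha_i\big(1-\alpha_i^{-x}\big).
\]
\end{lem}

\begin{proof}
The class $K+\sum_iD_i=\eta+\sum_i\alpha_iD_i$ restricts to $0$ on every
$D_j$. Therefore
\[
  \pi_*\Big(\big(K+\sum_iD_i\big)^2\Big)=(2g-2+n)\,\eta,
\]
and (P2) gives the first claim.

Restricting \eqref{eq:num} to $D_i$ gives $\alpha_i\psi_i=\eta$. Since $\psi_i$
is nef and $\alpha_i\psi_i\eta^{d-1}=\eta^d>0$, we get $\alpha_i>0$.

Comparing degrees on a fiber in \eqref{eq:num} gives
$\kappa_0=\sum_ia_i=u(1)$. For $j\geq1$, multiply \eqref{eq:num} by $K^j$ and
push forward:
\[
  \kappa_j=\eta\,\kappa_{j-1}+\sum_ia_i\alpha_i^{-j}\eta^j.
\]
As $u(j+1)-u(j)=\sum_ia_i\alpha_i^{-j}$, the formula follows by induction.
\end{proof}

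\begin{lem}\label{lem:concave}
We have $u(d)>0$, and for $1\leq i\leq d$,
\[
  u(i)\,u(d+1-i)\leq i\,(d+1-i)\,(2g-2)\,u(d).
\]
\end{lem}

\begin{proof}
Every function $\alpha_i^{-x}$ is convex and every $\alpha_i$ is positive, so
$u$ is concave. We have $u(0)=0$, and $u(d+1)\eta^d=K^{d+1}\geq0$ by (P1). Thus
$u$ is non-negative on $[0,d+1]$.

Concavity on $[0,i]$ and on $[d+1-i,d+1]$ gives
\[
  u(i)\leq i\,u(1)\qquad\text{and}\qquad u(d+1-i)\leq i\,u(d).
\]
For $i=d$ the second inequality reads $2g-2\leq d\,u(d)$, so $u(d)>0$. Taking
the product of the two inequalities, we find
\[
  u(i)\,u(d+1-i)\leq i^2(2g-2)\,u(d).
\]
The left hand side is invariant under $i\mapsto d+1-i$. We may therefore
replace $i^2$ by $\min(i,d+1-i)^2$, which is at most $i(d+1-i)$.
\end{proof}

\begin{prop}\label{prop:smooth}
Under the above assumptions, $d\leq b(g)$.
\end{prop}

\begin{proof}
Apply proposition \ref{prop:main} with $N=d+1$ and $Y=\eta$, and divide by
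$\eta^d$. By lemmas \ref{lem:kappa} and \ref{lem:concave},
\begin{align*}
  (\rho^{N}-1)\,u(d)
  &\leq 2^{-N}\sum_{i=1}^{N-1}\binom Ni u(i)\,u(N-i)\\
  &\leq(2g-2)\,u(d)\;2^{-N}\sum_{i=1}^{N-1}\binom Ni\, i\,(N-i)\\
  &=(2g-2)\,u(d)\,\frac{N(N-1)}4.
\end{align*}
Dividing by $u(d)$ gives \eqref{eq:bound}.
\end{proof}

\subsection{Families of stable curves}

\begin{proof}[Proof of theorem \ref{thm:A}]
Consider a family of stable marked curves over a smooth projective base, all
of whose fibers satisfy \eqref{eq:DR}. The line bundle
$\omega_\pi^{\otimes k}(-\sum_i\tau_iD_i)$ is trivial on the fibers, which are
connected and reduced. By Grauert's theorem it is a pullback from the base.
Hence \eqref{eq:num} holds with $a_i=\tau_i/k$. If $Z\subset\cM_{g,n}$, we
conclude by proposition \ref{prop:smooth}.

We claim that $Z$ meets the boundary in finitely many points. Otherwise there
is a family as above over a complete curve, with non-constant moduli map and
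only singular fibers. After a finite base change it has a section $\sigma$
passing through a node of each fiber. The residue trivializes
$\sigma^*\omega_\pi^{\otimes2}$, and $\sigma$ misses the $D_i$. Pulling back
\eqref{eq:num} along $\sigma$ gives $\deg\eta=0$. It follows that
\[
  \Big(K+\sum_iD_i\Big)^2=\Big(K+\sum_iD_i\Big)\sum_j\alpha_jD_j=0,
\]
which contradicts (P2). This proves the claim.

The boundary is the support of an effective Cartier divisor. If it meets $Z$,
the claim therefore gives $\dim Z\leq1$. Finally $b(g)\geq1$, since
$\rho^2\leq g$.
\end{proof}

\subsection{Abel--Jacobi sections and collisions of zeros}
Since $b(g)$ does not depend on the ramification data, we can apply theorem
\ref{thm:A} to all double ramification loci at once.

\begin{cor}
On a complete irreducible subvariety $Z\subset\cM_{g,n}$ of dimension greater
than $b(g)$, the $n$ sections $\sO_X\big((2g-2)p_i\big)\otimes\omega_X^{-1}$ of
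the universal jacobian are linearly independent over $\mathbb{Z}$.
\end{cor}

\begin{proof}
A non-trivial relation with coefficients $c_i$ is the condition \eqref{eq:DR}
with $\tau_i=(2g-2)c_i$ and $k=\sum_ic_i$. Theorem \ref{thm:A} forces $k=0$.

Take a non-constant family in $Z$ over a smooth complete curve. On its total
space $\sum_i\tau_iD_i$ is numerically a multiple of a fiber, so
$\tau_i\deg\psi_i$ does not depend on $i$. The $\tau_i$ take both signs and
$\deg\psi_i\geq0$, hence $D_j^2=-\deg\psi_j=0$ for some $j$. The non-zero class
$D_j$ is orthogonal to $K+\sum_iD_i$, which has positive square by (P2). This
contradicts the Hodge index theorem.
\end{proof}

\begin{cor}
Let $k\geq1$, and let $W$ be a complete irreducible subvariety of the
projectivized bundle of holomorphic $k$-differentials over $\cM_g$. If the
general member of $W$ has $n$ distinct zeros, then some member has at most
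$n-\dim W+b(g)$ distinct zeros.
\end{cor}

\begin{proof}
Order the $k(2g-2)$ zeros, counted with multiplicity. This replaces $W$ by a
finite irreducible cover $W_0$, which lies in a fiber power of the universal
curve. As long as some diagonal meets $W_j$ without containing it, let
$W_{j+1}$ be a component of the intersection. Each step lowers the dimension by
one, and lowers the general number of distinct zeros by at least one.

The process stops at some $W_r$ that every diagonal either contains or misses.
Then $W_r$ maps finitely to a double ramification locus, so
$\dim W-r\leq b(g)$.
\end{proof}

\section{Arbitrary complete families}
\label{sec:general}

In general the kappa classes are not proportional to the powers of one
divisor. We replace concavity by (P4), and apply proposition \ref{prop:main}
repeatedly.

\begin{lem}\label{lem:halving}
Let $m\geq1$. In each of the following inequalities, let $Y$ be an admissible
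class of complementary codimension.
\begin{enumerate}
\item We have $\kappa_{2m}Y\leq\rho^{-2m}\kappa_m^2Y$.
\item If $\kappa_1^mY>0$, then $\kappa_mY\leq(2g-2)^{1-m}\kappa_1^mY$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $N=2m+2$, and write $Y$ as the pushforward of a product of nef
divisors on $C^r$. Apply (P4) on $C^{r+2}$ to the numbers
\[
  s_i=K_1^iK_2^{N-i}\,Y=\kappa_{i-1}\kappa_{N-i-1}Y.
\]
The ample perturbation can be chosen symmetric in the first two factors. Thus
$(s_i)$ is a limit of positive log-concave sequences invariant under
$i\mapsto N-i$, and $s_i\leq s_{m+1}=\kappa_m^2Y$ for all $i$. Proposition
\ref{prop:main} now gives
\[
  (\rho^{2m+2}-1)\,\kappa_{2m}Y\leq\kappa_m^2Y.
\]
Since $\rho\geq4/3$, we have $\rho^{2m}(\rho^2-1)\geq1$, that is
$\rho^{2m+2}-1\geq\rho^{2m}$.

(2) Apply (P4) on $C^{r+1}$ to the numbers $s_j=K^j\kappa_1^{m+1-j}Y$. It gives
$s_1^{m-1}s_{m+1}\leq s_2^m$. Here $s_1=(2g-2)\kappa_1^mY$, $s_2=\kappa_1^mY$
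and $s_{m+1}=\kappa_mY$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:B}]
We may assume $d\geq1$. Then $\kappa_1^d>0$ by (P2). A pseudo-effective divisor
has non-negative intersection with any product of nef divisors. So for
$j\geq1$ and any admissible $Y$ of codimension $d-j$, the hypothesis gives
\[
  \kappa_jY\geq\frac{t}{2g-2}\,\kappa_{j-1}\kappa_1Y.
\]
By induction on $j$,
\begin{equation}\label{eq:lower}
  \kappa_jY\geq t^j(2g-2)^{1-j}\kappa_1^jY.
\end{equation}
In particular every kappa monomial of degree $d$ is positive, and the case
$j=1$ shows that $t\leq1$.

Put $m=\lceil\log_2(2g-2)\rceil$. If $d<m$ there is nothing to prove. Otherwise
let $s\geq0$ be the integer with $2^sm\leq d<2^{s+1}m$, and put $e=2^sm$. For
$0\leq j<s$, apply part (1) of lemma \ref{lem:halving} to each of the $2^j$
factors $\kappa_{e/2^j}$ in turn. This gives
\[
  (\kappa_{e/2^j})^{2^j}\kappa_1^{d-e}
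  \leq\rho^{-e}\,(\kappa_{e/2^{j+1}})^{2^{j+1}}\kappa_1^{d-e}.
\]
We chain these inequalities, and then apply part (2) to each of the $2^s$
factors $\kappa_m$:
\[
  \kappa_e\kappa_1^{d-e}\leq\rho^{-se}\kappa_m^{2^s}\kappa_1^{d-e}
  \leq\rho^{-se}(2g-2)^{2^s-e}\kappa_1^d.
\]
Comparison with \eqref{eq:lower} for $j=e$ yields
$t^e\leq\rho^{-se}(2g-2)^{2^s}$. Hence
\[
  t\leq\rho^{-s}(2g-2)^{1/m}\leq2^{1-s}\Big(1+\frac1g\Big)^s.
\]
Diaz's theorem gives $2^s\leq d\leq g-2$. Therefore $s\leq g/2$ and
$(1+1/g)^s<2$. We conclude that $t<2^{2-s}<8m/d$.
\end{proof}

\begin{rem}
Under the assumptions of lemma \ref{lem:kappa}, suppose that all $a_i$ are
non-negative. Then $K-\eta$ is effective, and $\kappa_1=u(2)\eta$ with
$u(2)\leq2(2g-2)$. So the pseudo-effectivity hypothesis of theorem
\ref{thm:B} holds with $t=1/2$. When poles are present $K-\eta$ need not be
effective, which is why theorem \ref{thm:A} requires lemma \ref{lem:concave}.
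\end{rem}

\end{document}
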